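# The exact rank threshold for base points of the generalized theta divisor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth complex projective curve of genus $g\ge2$. We prove that the theta linear system on $SU_X(r)$ has a base point if and only if $r\ge5$, or $r=4$ and $X$ is hyperelliptic. In particular it is base point free in rank three on every curve, as conjectured by Beauville. We also construct large families of stable base points in every rank $r\ge9$.

## 1. Introduction

Let $SU_X(r)$ be the moduli space of semistable bundles of rank $r$ and trivial determinant on $X$. Let $\mathcal B_r\subset SU_X(r)$ be the base locus of the theta linear system, and let $r(X)$ be the least $r$ with $\mathcal B_r\neq\emptyset$. Adding trivial summands shows that $\mathcal B_r\ne\emptyset$ for all $r\ge r(X)$.

### Previous results

*Upper bounds.* Raynaud [R] found the first base points. Popa [Po] proved that $\mathcal B_r\neq\emptyset$ for $r\ge\rho(g)=\binom{g\gamma}{\gamma}$, where $\gamma=\lfloor (g+1)/2\rfloor$, and that stable base points exist in some ranks. Arcara [A] obtained $r(X)\le\min\{2^g,(g+1)(g+2)/2\}$. The best bounds we know of are due to Pauly [Pa]:
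$$r(X)\le g+2\ \text{ for every }X,\qquad r(X)\le4\ \text{ for hyperelliptic }X.$$

*Lower bounds.* Raynaud [R] proved that $r(X)\ge3$ always, and that $r(X)\ge4$ if $g=2$ or $X$ is general. Beauville proved $r(X)\geq 4$ for all curves of genus three [B2] and conjectured it for all curves [B1, §6].

*Dimension.* Popa [Po] proved that $\dim\mathcal B_r\ge(k-1)g$ for $r\ge\rho(k,g)=\binom{kg\gamma}{\gamma}$. Using direct sums, Arcara [A, Theorem 2] proved
$$\dim\mathcal B_r\ge (r-r(X))^2(g-1)+1\qquad\text{for } r>r(X).\tag{1}$$
Schneider [S] used Raynaud's bundles of rank $n^g$ to construct families of base points of codimension about $n^{g-1}gr$, for $r$ a multiple of $n^g$.

### New results

We determine $r(X)$ for every curve.

**Theorem A.** *For every smooth complex projective curve $X$ of genus $g\ge2$,*
$$r(X)=\begin{cases}4&\text{if $X$ is hyperelliptic,}\\5&\text{otherwise.}\end{cases}$$

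Three assertions here are new:

* base points exist in rank five in every genus;
* there are no base points in rank three on any curve;
* there are no base points in rank four on any non-hyperelliptic curve.

The proof also recovers Pauly's bound for hyperelliptic curves. Together with (1) and the inequality $g\le 2(g-1)$, Theorem A removes the genus from both thresholds in Popa's theorem.

**Corollary.** *The optimal value of $\rho(g)$ is $4$ for $g=2$ and $5$ for all $g\ge3$. For $r\ge6$ one has $\dim\mathcal B_r\ge(r-5)^2(g-1)+1$. Hence, for $k\ge2$, one can take $\rho(k,g)=5+\lceil\sqrt{2(k-1)}\,\rceil$.*

The families in (1) are strictly semistable. For stable bundles we prove the following.

**Theorem B.** *For every $X$ and every $r\ge9$, the locus of stable bundles in $\mathcal B_r$ is nonempty and has dimension at least*
$$\dim SU_X(r)-(8g-9)r-1.$$

The coefficient of $r$ in this codimension bound is linear in $g$, where Schneider's is exponential. For $r\ge13$ the bound also exceeds the one in the Corollary.

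### Conventions

Write $J^n=\operatorname{Pic}^n(X)$ and $J=J^0$. We use additive notation for divisor classes and write $E(\eta)$ for the twist of $E$ by $\eta$. The canonical bundle is $K$. A bundle $E$ has *property $(*)$* if
$$H^0(E(\xi))\neq0\quad\text{for all }\xi\in J.$$
By semicontinuity it suffices to check this for general $\xi$.

By [BNR], a bundle $E_0\in SU_X(r)$ lies in $\mathcal B_r$ if and only if $H^0(E_0(\eta))\ne0$ for all $\eta\in J^{g-1}$. Up to twisting, base points are therefore the semistable bundles $E$ with $\chi(E)=0$ and property $(*)$. If $E$ is such a bundle, one of its Jordan–Hölder factors has $(*)$. In particular, base points of rank $r(X)$ are stable.

## 2. A base point of rank five

We write the commutator $ab-ba$ as a system of linear conditions on sections. Twists by line bundles make $a$ and $b$ scalars, so the system has a solution. A suitable twist of rank two makes the commutator invertible, which proves semistability.

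The encoding is a form of Higman's linearization trick, and the underlying configuration is Segre's five associated planes in $\mathbb P^4$. The semistability test is the easy direction of Faltings' criterion [F].

Fix a line bundle $B$ of degree $g+1$ and five general points $p_1,\dots,p_5\in X$. Let $E\subset B^{\oplus5}$ be the sheaf of local sections $(f_1,\dots,f_5)$ satisfying
$$\begin{array}{ll}
f_2=f_4=f_5&\text{at }p_1,\\
f_1=f_3=f_5&\text{at }p_2,\\
f_1+f_4=f_2+f_3=f_5&\text{at }p_3,\\
f_1=f_2=0&\text{at }p_4,\\
f_3=f_4=0&\text{at }p_5.
\end{array}\tag{2}$$
Then $E$ has rank five and $\chi(E)=10-10=0$.

**Proposition 2.1.** *The bundle $E$ is semistable and has $(*)$. If $X$ is hyperelliptic, $E$ has a semistable quotient of rank four with $\chi=0$ and property $(*)$.*

**Lemma 2.2.** *Let $a,b$ be endomorphisms of a vector space $Y$. In $W=Y\oplus Y$ put*
$$W_1=0\oplus Y,\quad W_2=Y\oplus0,\quad W_3=\{(v,v)\},\quad W_4=\{(av,v)\},\quad W_5=\{(bv,v)\}.$$
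*The space of $(f_1,\dots,f_5)\in W^5$ satisfying the $j$-th line of (2) modulo $W_j$, for every $j$, is isomorphic to $\ker(ab-ba)$.*

*Proof.* Write $f_i=(u_i,v_i)$. The first two lines say that $u_2=u_4=u_5$ and $v_1=v_3=v_5=:v$. The third then says that $v_4=u_1$ and $v_2=u_3$. The last two say
$$u_1=av,\quad u_2=av_2,\quad u_3=bv,\quad u_4=bv_4.$$
All unknowns are thus determined by $v$. The only remaining condition is $u_2=u_4$, that is, $abv=bav$. ∎

*Proof of Proposition 2.1.* Call a bundle $F$ of degree zero and rank $k$ *good* if
$$H^0(B\otimes F(-p_i-p_j))=0\quad\text{for }ij\in\{12,13,23,24,25\}.$$
This is an open condition. These five bundles have $\chi=0$, so their $H^1$ also vanishes. Hence $W=H^0(B\otimes F)$ has dimension $2k$, and each $W_j=H^0(B\otimes F(-p_j))$ has dimension $k$.

We have $W=W_2\oplus W_1$, and $W_3,W_4,W_5$ are graphs of maps $W_1\to W_2$. The first of these maps is invertible, and we use it to identify $W_2$ with $Y_F:=W_1$. We are then in the situation of Lemma 2.2, with operators $a_F,b_F$ on $Y_F$, and
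$$H^0(E\otimes F)\cong\ker[a_F,b_F].\tag{3}$$
The construction of $(Y_F,a_F,b_F)$ works in families, and it commutes with base change and direct sums.

A general $\xi\in J$ is good, and $a_\xi,b_\xi$ are scalars. By (3), $E$ has $(*)$.

*The map $\xi\mapsto(a_\xi,b_\xi)$ from the good locus in $J$ to $\mathbb C^2$ is dominant.* Its fibre over $(0,0)$ is defined by $W_1=W_4=W_5$, or equivalently by
$$H^0(B(\xi-p_1-p_4-p_5))\ne0.$$
This line bundle has degree $g-2$, so the fibre has dimension at most $g-2$. It therefore suffices to show that the fibre is nonempty.

Since $g\ge2$ and the $p_i$ are general, none of the five classes $p_1+p_4+p_5-p_i-p_j$, with $ij$ as above, is effective. Each has degree one, hence $h^1=g-2$. They therefore remain non-effective after adding a general effective divisor $D$ of degree $g-2$. So the class $\xi$ with $B(\xi)=\mathcal O(p_1+p_4+p_5+D)$ is good and lies in the fibre.

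*Semistability.* By dominance, we can choose a good $\xi$ and $\alpha,\beta\in T_\xi J=H^1(\mathcal O_X)$ with
$$da(\alpha)=db(\beta)=1,\qquad da(\beta)=db(\alpha)=0.$$
The bundle $F_0=\mathcal O(\xi)\otimes\mathbb C^2$ has a smooth versal deformation, with tangent space $H^1(\mathcal O_X)\otimes\operatorname{End}(\mathbb C^2)$. Trivialize $Y_F$ locally on it, extending the obvious identification $Y_{F_0}\cong\mathbb C^2$. Since $a_{F_0}$ and $b_{F_0}$ are scalars, the derivatives of $a_F$ and $b_F$ at $F_0$ do not depend on the extension chosen.

If $P$ is diagonalizable, the first order deformation $v\otimes P$ is a direct sum of deformations of $\mathcal O(\xi)$. So the derivatives in this direction are $da(v)P$ and $db(v)P$. Take a curve $F_t$ in the deformation space with tangent vector $\alpha\otimes P_1+\beta\otimes P_2$, where
$$P_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad P_2=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
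Then $a_{F_t}=a_\xi+tP_1+O(t^2)$ and $b_{F_t}=b_\xi+tP_2+O(t^2)$. Hence
$$[a_{F_t},b_{F_t}]=t^2[P_1,P_2]+O(t^3)$$
is invertible for small $t\neq0$, and (3) gives $H^0(E\otimes F_t)=0$. Every subbundle $S\subset E$ then satisfies $2\chi(S)=\chi(S\otimes F_t)\le0$. Thus $E$ is semistable.

*The hyperelliptic case.* Let $H$ be the hyperelliptic line bundle. The five lines $H^0(H(-p_j))$ in the plane $H^0(H)$ are distinct. Lemma 2.2 with $\dim Y=1$ gives a nonzero map $B\otimes H^{-1}\to E$. Its source has degree $g-1$, so its cokernel $\bar E$ is a semistable bundle of rank four with $\chi=0$. For general $\xi$ we have $H^0(B\otimes H^{-1}(\xi))=0$, so $H^0(E(\xi))$ injects into $H^0(\bar E(\xi))$. Hence $\bar E$ has $(*)$. ∎

## 3. Ranks at most four

The next proposition completes the proof of Theorem A.

**Proposition 3.1.** *Let $E$ be a stable bundle of rank $r\le4$ with $\chi(E)=0$ and property $(*)$. Then $r=4$ and $X$ is hyperelliptic.*

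We will see that the sections of the twists $E(\xi)$ form a line bundle $L^{-1}$ on $J$. Positivity forces $r=4$ and $L\equiv2\Theta$. The evenness of second order theta functions then produces a rank two bundle attaining equality in Clifford's inequality.

### Preliminaries

Let $\Theta\subset J$ be a symmetric theta divisor, and write $\Theta_u=\Theta+u$. The symbol $\equiv$ denotes numerical equivalence. We identify numerical classes on the various $J^n$ by translation.

Fix $x_0\in X$. Let $\mathcal P_n$ be the Poincaré bundle on $X\times J^n$ which is trivial on $\{x_0\}\times J^n$, and let $\pi$ be the projection to $J^n$. We use the following standard facts (see [ACGH] and [BL]).

**(J1)** For every bundle $F$ on $X$, $\det R\pi_*(F\otimes\mathcal P_n)\equiv-(\operatorname{rk}F)\Theta$.

**(J2)** The bundle $\mathcal P^x:=\mathcal P_0|_{\{x\}\times J}$ is isomorphic to $\mathcal O(\Theta_{x-x_0}-\Theta)$.

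To check the sign, let $\kappa$ be the theta characteristic defining $\Theta$. Take determinants of cohomology for the two inclusions $\kappa\subset\kappa(x_0)\supset\kappa(x_0-x)$. This gives $\mathcal O(-\Theta)\cong\mathcal O(-\Theta_{x-x_0})\otimes\mathcal P^x$.

**(J3)** A line bundle $N$ on $J$ is ample if $H^0(N\otimes\alpha)\ne0$ for all $\alpha$ in a subset of $\operatorname{Pic}^0(J)$ whose differences generate a dense subgroup.

Indeed, each such $N\otimes\alpha$ is trivial on the identity component of the kernel of $\phi_N:J\to\operatorname{Pic}^0(J)$. So all of $\operatorname{Pic}^0(J)$ is trivial on this component, which must be zero. An effective nondegenerate line bundle is ample.

**(J4)** Let $\operatorname{tr}N$ be the sum of the eigenvalues of the Hermitian form of $N$ with respect to that of $\Theta$. It is additive in $N$ and nonnegative for effective $N$. If $N$ is ample, the eigenvalues are positive with product $\chi(N)\ge1$. By the arithmetic–geometric mean inequality, $\operatorname{tr}N\ge g$, with equality only if $N\equiv\Theta$.

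We also need two lemmas.

**Lemma 3.2.** *Let $S$ be a bundle such that $S(\zeta)$ is generically generated by global sections for general $\zeta\in J^1$. Then $\chi(S)\ge0$.*

*Proof.* The same hypothesis holds in every degree $n\ge1$. Let $k_n=h^0(S(\eta))$ for general $\eta\in J^n$. Evaluation at a general point gives $k_n-k_{n-1}=\operatorname{rk}S$ for $n\ge1$. For large $n$ we have $k_n=\chi(S)+n\operatorname{rk}S$. Hence $\chi(S)=k_0\ge0$. ∎

Below, $\mathbb P(V)$ is the space of lines in $V$.

**Lemma 3.3.** *Let $f:J\dashrightarrow\mathbb P(V)$ be given by sections of an ample line bundle $L$ whose common zero locus has codimension at least two. Suppose that $f(\zeta-X)$ lies in a line for general $\zeta\in J^1$. Then the image of $f$ lies in a line.*

*Proof.* A general curve $\zeta-X$ misses the common zero locus. Since $L$ is ample, $f$ is nonconstant on it, so its image spans a two-dimensional subspace $\ell(\zeta)\subset V$. We must show that the rational map $\ell:J^1\dashrightarrow\operatorname{Gr}(2,V)$ is constant.

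Let $L_\zeta$ be the pullback of $L$ under $q\mapsto\zeta-q$. Since $\phi_L$ is an isogeny, $L_\zeta$ is a general line bundle of its degree when $\zeta$ is general. It has sections, so $H^0(K\otimes L_\zeta^{-1})=0$. In a basis $e_1,e_2$ of $\ell(\zeta)$, write
$$f(\zeta-q)=[\varphi_1(q)e_1+\varphi_2(q)e_2],$$
where $\varphi_1,\varphi_2\in H^0(L_\zeta)$ have no common zero.

The derivative of $\ell$ at $\zeta$ is a linear map
$$d\ell:H^0(K)^*\to\operatorname{Hom}(\ell(\zeta),V/\ell(\zeta)).$$
Given a linear form $\mu$ on $V/\ell(\zeta)$, define $\omega_1,\omega_2\in H^0(K)$ by $\omega_i(v)=\mu(d\ell(v)e_i)$.

Fix $q\in X$. For $p$ near $q$, the subspace $\ell(\zeta-q+p)$ contains the fixed line $f(\zeta-q)$. The tangent vector of $p\mapsto\zeta-q+p$ at $p=q$ is evaluation of one-forms at $q$. Differentiating at $p=q$ therefore shows that $\omega_1\varphi_1+\omega_2\varphi_2$ vanishes at $q$.

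As $q$ is arbitrary, $\omega_1\varphi_1+\omega_2\varphi_2=0$. Thus $(\omega_1,\omega_2)=h\cdot(\varphi_2,-\varphi_1)$ with $h\in H^0(K\otimes L_\zeta^{-1})=0$. Hence $d\ell=0$ at a general point, and $\ell$ is constant. ∎

### Proof of Proposition 3.1

By Serre duality, $E^\dagger=E^*\otimes K$ satisfies the same hypotheses as $E$. Every step below therefore applies to $E^\dagger$ as well.

**Step 1.** *Let $h_n=h^0(E(\eta))$ for general $\eta\in J^n$. Then $h_{-1}=0$, $h_0=1$ and $h_1=r$.*

Let $S_\eta\subset E$ be the subbundle generically generated by $H^0(E(\eta))$. For general $\eta\in J^n$, its rank is $d_n=h_n-h_{n-1}$. Since $S_\eta\subset S_{\eta+p}$, the sequence $(d_n)$ is nondecreasing. We have $h_n=0$ for $n\ll0$ and $h_n=rn$ for $n\gg0$. Therefore
$$0<h_0=\sum_{n\le0}d_n=\sum_{n\ge1}(r-d_n).\tag{4}$$

We claim that $0<d_n=d_{n+1}<r$ is impossible. The sequence for $E^\dagger$ is $(r-d_{1-n})$, so we may assume $n\le0$. The equality gives
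$$S_\eta=S_{\eta+p}=S_{\eta+p-q}$$
for general $(\eta,p,q)\in J^n\times X\times X$. Iterating $g$ times shows that $S_\eta$ is a fixed subbundle $S$ for general $\eta\in J^n$. Then $S(\zeta)$ is generically generated for general $\zeta\in J^1$. Lemma 3.2 gives $\chi(S)\ge0$, contradicting stability.

By (4) and the claim, $0<d_0<d_1<r\le4$. If $d_{-1}>0$, then $r=4$ and $(d_{-2},\dots,d_2)=(0,1,2,3,4)$, so the sums in (4) are $3$ and $1$. If $d_2<r$, they are similarly $1$ and $3$. Both are impossible, so $d_{-1}=0$ and $d_2=r$.

Now (4) gives $h_0=d_0=r-d_1$, and $d_0<d_1$ gives $2h_0<r$. Hence $h_0=1$, $h_{-1}=0$ and $h_1=r$.

**Step 2.** *The locus $\Sigma=\{\lambda\in J^{-1}:H^0(E(\lambda))\ne0\}$ has codimension at least two.*

It is a proper closed subset by Step 1. Suppose it contains an irreducible divisor $D$. Since $X$ generates $J$, we have $D+X=J$.

For general $\xi\in J$, let $Z_\xi$ be the zero divisor of a generator of $H^0(E(\xi))$, and let $m$ be its degree. The rational map $\psi(\xi)=\xi-Z_\xi$ from $J$ to $J^{-m}$ is a homomorphism followed by a translation.

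Fix a general $\lambda\in D$ and a nonzero section of $E(\lambda)$, with zero divisor $Z$. For general $p$ this section generates $H^0(E(\lambda+p))$, so $Z_{\lambda+p}=Z+p$. Thus $\psi$ is constant on $\lambda+X$, and hence is a constant $\psi_0$.

It follows that $\xi-\psi_0$ is effective for general $\xi$, so $m\ge g$. But $H^0(E(\psi_0))\ne0$, so $E$ contains a line bundle of degree $m$. This contradicts stability.

**Step 3.** *The line bundle $L$.*

Represent $R\pi_*(E\otimes\mathcal P_0)$ by a map $\partial:\mathcal K^0\to\mathcal K^1$ of vector bundles on $J$. They have the same rank, and $\partial$ has generic corank one.

The kernel of $\partial$ is reflexive of rank one, so it is a line bundle $L^{-1}$. It is saturated in $\mathcal K^0$, hence a subbundle outside a closed set $\Gamma$ of codimension at least two. We obtain a section
$$s\in H^0(X\times J,\ E\otimes\mathcal P_0\otimes L)$$
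whose restriction $s_\xi\in H^0(E(\xi))$ is nonzero for $\xi\notin\Gamma$. Write $[s(x,\xi)]\subset E_x$ for the subspace, of dimension at most one, defined by its value at $(x,\xi)$.

For every $x\in X$, the section $s(x,\cdot)\in E_x\otimes H^0(L\otimes\mathcal P^x)$ vanishes only inside $\Gamma\cup(\Sigma+x)$, which has codimension at least two. In particular every $L\otimes\mathcal P^x$ is effective. By (J2) and (J3), $L$ is ample.

**Step 4.** *For general $\zeta\in J^1$, the lines $H^0(E(\zeta-q))$, with $q\in X$ general, span $H^0(E(\zeta))$. For every $x$ and general $\zeta$, the lines $[s(x,\zeta-q)]$ span a hyperplane of $E_x$.*

Let $m$ be the dimension of the first span for general $\zeta$. Fix $x$ and take $\zeta$ general. Then $h^0(E(\zeta-x))=1$, so by continuity the span contains $H^0(E(\zeta-x))$. This is the kernel of evaluation at $x$. Hence the lines $[s(x,\zeta-q)]$ span a space of dimension $m-1$. It remains to prove that $m=r$.

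If $m<r$, then $m-1\le2$. Apply Lemma 3.3 to the map $\xi\mapsto[s(x,\xi)]$, which is nonconstant on a general curve $\zeta-X$. We find that $m-1=2$, and that for every $x$ all the spaces $[s(x,\xi)]$ lie in a single two-dimensional subspace of $E_x$.

The sections $s_\xi$ therefore generate a subbundle $S\subset E$ of rank two, and $S(\zeta)$ is generically generated for general $\zeta\in J^1$. Since $r\geq 3$ by Step 1, Lemma 3.2 contradicts stability.

**Step 5.** *The class $L-\Theta$ is ample.*

By Step 2 for $E^\dagger$, the open set $U=\{\zeta\in J^1:H^1(E(\zeta))=0\}$ has complement of codimension at least two. On $U$, the sheaf $\mathcal W=\pi_*(E\otimes\mathcal P_1)$ is locally free of rank $r$. By (J1), its determinant extends to a line bundle $\mathcal D\equiv-r\Theta$ on $J^1$.

Let $\tau_q:J^1\to J$ be the map $\zeta\mapsto\zeta-q$. We have $(1\times\tau_q)^*\mathcal P_0\cong\mathcal P_1(-\{q\}\times J^1)$. This gives a map $\tau_q^*L^{-1}\to\mathcal W$, whose image at a general $\zeta$ is $H^0(E(\zeta-q))$.

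By Step 4, the wedge product of these maps for general $q_1,\dots,q_r$ is nonzero. It extends across the complement of $U$, so
$$H^0\big(J^1,\ \mathcal D\otimes\tau_{q_1}^*L\otimes\dots\otimes\tau_{q_r}^*L\big)\ne0.$$
These line bundles have numerical class $r(L-\Theta)$. Fix general $q_2,\dots,q_r$ and let $q_1$ vary in a dense open subset of $X$. The resulting line bundles differ by the elements $\phi_L(q_1-q_1')$. These generate a dense subgroup of $\operatorname{Pic}^0(J)$, because $\phi_L$ is an isogeny. By (J3), $L-\Theta$ is ample.

**Step 6.** *We have $r=4$ and $L\equiv2\Theta$.*

By Serre duality, the transpose $\partial^*$ represents $R\pi_*(E^\dagger\otimes\mathcal P_0^{-1})$. Its kernel is $M^{-1}$, where $M$ is the pullback under $-1$ of the line bundle attached to $E^\dagger$ in Step 3. So $M-\Theta$ is also ample.

Put $\delta=\det\mathcal K^1\otimes(\det\mathcal K^0)^{-1}\equiv r\Theta$. The adjugate of $\partial$ is a nonzero map $\mathcal K^1\to\mathcal K^0\otimes\delta$, and its compositions with $\partial$ on both sides vanish. It is therefore a nonzero section of $\delta\otimes L^{-1}\otimes M^{-1}$. By (J4),
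$$2g\le\operatorname{tr}(L-\Theta)+\operatorname{tr}(M-\Theta)\le(r-2)g.$$
Hence $r=4$ and $\operatorname{tr}(L-\Theta)=g$. By (J4) again, $L\equiv2\Theta$.

**Step 7.** *There is a class $c\in J^{-1}$ such that*
$$[s(x,\xi)]=[s(x,c+x-\xi)]\quad\text{for all }x\in X,\ \xi\in J.\tag{5}$$

Write $L=\mathcal O(\Theta+\Theta_u)$ with $u\in J$. By (J2) and the theorem of the square, $L\otimes\mathcal P^x\cong\mathcal O(2\Theta_w)$, where $2w=u+x-x_0$. All sections of $\mathcal O(2\Theta)$ are even. So all sections of $\mathcal O(2\Theta_w)$ are invariant under the natural lift of $\xi\mapsto2w-\xi$. This gives (5) with $c=u-x_0$.

**Step 8.** *There is a generically generated bundle $G$ on $X$ of rank two and degree $2g-4$ with $h^0(G)\ge g$.*

Fix a general $\xi\in J$ and put $\lambda=c-\xi\in J^{-1}$. Let $t$ generate $H^0(E^\dagger(-\xi))$. By Step 2 for $E$ and $E^\dagger$, both $s_\xi$ and $t$ vanish nowhere. Define subbundles of $E$ by
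$$A=\operatorname{im}\big(s_\xi:\mathcal O(-\xi)\to E\big),\qquad T=\ker\big(t:E\to K(-\xi)\big).$$
Then $A$ has rank one and degree $0$, while $T$ has rank three and degree $2g-2$.

For $x\ne q$, the pairing of $t$ with $s_{\xi+x-q}$ is a section of $K(x-q)$. Every such section vanishes at $x$, by the residue theorem. Together with (5), this gives
$$[s(x,\lambda+q)]=[s(x,\xi+x-q)]\subset T_x.\tag{6}$$
Thus $s_{\lambda+q}$ is a section of $T(\lambda+q)$ for every $q$. Taking $x=q$ in (5) gives
$$[s(q,\lambda+q)]=[s(q,\xi)]=A_q.$$
It follows that $A\subset T$. Moreover, $s_{\lambda+q}$ is a meromorphic section of $T(\lambda)$ whose only pole is a simple pole at $q$, with nonzero principal part in $A(\lambda)$.

Put $G=(T/A)(\lambda)$. It has rank two and degree $2g-4$. Each $s_{\lambda+q}$ induces a holomorphic section of $G$. By (6) and Step 4, applied with $x=x_0$ and $\zeta=\xi+x_0$, these sections generate $G$ at $x_0$.

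Consider the coboundary map
$$H^0(G)\to H^1(A(\lambda))=H^0(K\otimes A(\lambda)^{-1})^*.$$
Up to sign, it sends the section induced by $s_{\lambda+q}$ to the class of the principal part of $s_{\lambda+q}$. This class is a nonzero multiple of evaluation at $q$. The evaluations span the target, so the coboundary is surjective. Since $\deg A(\lambda)=-1$, we obtain $h^0(G)\ge h^1(A(\lambda))=g$.

**Step 9.** *The curve $X$ is hyperelliptic.*

Suppose not. Then $g\ge3$, so some nonzero section of $G$ vanishes at $x_0$. It generates a line subbundle $G_1$ of positive degree. The quotient $G_2=G/G_1$ is generically generated, so $\deg G_2\ge0$. Both degrees are therefore at most $2g-4$.

Clifford's theorem gives $h^0(G_i)\le\frac12\deg G_i+1$. The inequality is strict for $G_1$, because $X$ is not hyperelliptic and $0<\deg G_1<2g-2$. Hence
$$h^0(G)<\tfrac12(2g-4)+2=g,$$
contradicting Step 8. This proves Proposition 3.1 and Theorem A. ∎

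## 4. Stable base points: proof of Theorem B

Following Schneider [S], we consider bundles that receive a map from a fixed bundle with $(*)$ and slope less than $g-1$. Our examples let us replace Raynaud's bundle by one of rank at most eight.

**Lemma 4.1.** *There is a bundle $R$ of rank eight with property $(*)$ such that*
$$\chi(R)=-1\quad\text{and}\quad\chi(R')<0\ \text{ for every nonzero subsheaf }R'\subset R.\tag{7}$$

*Proof.* We first find non-isomorphic stable bundles $E_1,E_2$ with $\chi=0$ and property $(*)$, and surjections $E_i\to N$, where $\chi(N)=h^0(N(\xi))=1$ for general $\xi\in J$.

If $X$ is hyperelliptic, take $E_1$ of rank four, let $E_2$ be a general twist of $E_1$ of degree zero, and let $N$ be the skyscraper sheaf $\mathbb C_{x_0}$.

Otherwise, let $E_1$ be the bundle (2), and obtain $E_2$ by replacing $p_1$ with another general point. Both are stable by Theorem A, and their determinants differ. Under the projection $(f_1,\dots,f_5)\mapsto(f_1,f_3)$ they have the same image $N\subset B^{\oplus2}$. It is defined by
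$$f_1(p_2)=f_3(p_2),\qquad f_1(p_4)=0,\qquad f_3(p_5)=0.$$
Thus $\chi(N)=1$. For good $\xi$, the sections of $N(\xi)$ are the pairs $((av,v),(bv,v))$ in the notation of Lemma 2.2, so $h^0(N(\xi))=1$.

In both cases, $R=\ker(E_1\oplus E_2\to N)$ has rank eight and $\chi(R)=-1$. Also $h^0(R(\xi))\ge2-1$ for general $\xi$. The only nonzero subsheaves of $E_1\oplus E_2$ with $\chi\ge0$ are $E_1$, $E_2$ and $E_1\oplus E_2$, and none lies in $R$. ∎

From now on, let $R$ have minimal rank $n$ among bundles satisfying $(*)$ and (7). Then $n\le8$.

**Lemma 4.2.** *Let $R'$ be maximal among the proper subsheaves of $R$ with $\chi=-1$. Then $S=R/R'$ is a vector bundle, and $\dim\operatorname{Hom}(R',S)\le\operatorname{rk}S$.*

*Proof.* By (7), $R'$ is saturated. We have $\chi(S)=0$, and $S$ is stable by (7) and the maximality of $R'$. By the minimality of $n$, the bundle $R'$ does not have $(*)$. Hence $S$ has $(*)$, and Theorem A gives $\operatorname{rk}S\ge4\ge\operatorname{rk}R'$.

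A nonzero map $f:R'\to S$ is injective. Otherwise, by (7), its image would be a subsheaf of $S$ of smaller rank with $\chi\ge0$.

Suppose $f$ is not injective on the fibre at $y$. Then the saturation of its image has $\chi\ge0$, so it equals $S$. This forces $\det S\cong(\det R')(y)$, which holds for at most one point $y$.

At any other point $x$, evaluation on a nonzero vector of $R'_x$ embeds $\operatorname{Hom}(R',S)$ into $S_x$. ∎

**Existence of a stable base point.** Let $r\ge9$, put $m=r-n\ge1$, and let $Q$ be a general stable bundle of rank $m$ with $\chi(Q)=1$. Every proper subsheaf of $Q$ has $\chi\le0$. We claim that for general $e\in\operatorname{Ext}^1(Q,R)$, the middle term of
$$0\to R\to E\to Q\to0$$
is stable.

If it is not, there is a nonzero proper subbundle $F\subset E$ with $\chi(F)\ge0$. We show that each of the two possible cases confines $e$ to a subset which is not dense.

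*Case 1: $F\cap R\neq0$.* By (7), the image of $F$ in $Q$ has $\chi\ge1$. So $F$ surjects onto $Q$, and $F\cap R$ is a proper subsheaf of $R$ with $\chi=-1$. Enlarge it to a subsheaf $R'$ as in Lemma 4.2, and put $S=R/R'$.

Then $e$ lies in the kernel of the surjection $\operatorname{Ext}^1(Q,R)\to\operatorname{Ext}^1(Q,S)$. This kernel has codimension at least
$$-\chi(Q^*\otimes S)=\big(m(g-1)+1\big)\operatorname{rk}S>\operatorname{rk}S.$$
By Lemma 4.2, the Quot scheme of $R$ has dimension at most $\operatorname{rk}S$ at the point $R\to S$. So the union of these kernels is not dense.

*Case 2: $F\cap R=0$.* The extension splits over the image of $F$ in $Q$. After shrinking that image if necessary, it splits over a subsheaf $Q'\subset Q$ of some rank $k\ge1$ with $\chi(Q')=0$.

Such subsheaves depend on at most $k$ parameters. For $k=m$ they are the subsheaves of colength one, which depend on $m$ parameters. For $k<m$ they are subbundles. The stack of pairs $Q'\subset Q$ with these invariants has dimension
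$$m^2(g-1)+\chi\big(Q'^*\otimes (Q/Q')\big)=m^2(g-1)+k-k(m-k)(g-1).$$
This is at most the dimension $m^2(g-1)$ of the stack of bundles $Q$. So a general $Q$ has only finitely many such subbundles.

For each $Q'$, the kernel of the surjection $\operatorname{Ext}^1(Q,R)\to\operatorname{Ext}^1(Q',R)$ has codimension at least
$$-\chi(Q'^*\otimes R)=k\big(n(g-1)+1\big)>k.$$
Again the union of these kernels is not dense.

This proves the claim. The stable bundle $E$ has rank $r$ and $\chi(E)=0$, and it has $(*)$ because it contains $R$.

**The dimension bound.** Let $R_0\subset R$ be a subbundle of minimal rank with $(*)$. By (7),
$$\deg R_0\le8(g-1)-1=8g-9.$$
Any bundle $E'$ receiving a nonzero map from $R_0$ has $(*)$. Indeed, the kernel of the map has smaller rank than $R_0$, so its general twist has no sections. Hence $H^0(R_0(\xi))$ injects into $H^0(E'(\xi))$ for general $\xi$.

In the moduli space of stable bundles of rank $r$ and determinant $\det E$, consider
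$$Z=\{E':\operatorname{Hom}(R_0,E')\ne0\}.$$
This locus contains $E$. Étale locally, it is the locus where a map of vector bundles fails to be injective, the rank of the target minus that of the source being
$$-\chi(R_0^*\otimes E')=r\deg R_0.$$
The usual bound for determinantal loci shows that $Z$ has codimension at most $(8g-9)r+1$.

Twisting by the inverse of an $r$-th root of $\det E$ identifies $Z$ with a locus of stable points of $\mathcal B_r$. This proves Theorem B. ∎
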